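\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\sA{\mathscr{A}}
\newcommand\sS{\mathscr{S}}
\newcommand\sT{\mathscr{T}}
\newcommand\fg{\mathfrak{g}}
\newcommand\eps{\varepsilon}
\newcommand\SU{\operatorname{SU}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\dist{\operatorname{dist}}
\newcommand\vol{\operatorname{vol}}

\begin{document}

\title[Coulomb gauges in every dimension]{Coulomb gauges and Uhlenbeck compactness for connections of arbitrary energy in every dimension}
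\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uhlenbeck's theorem on Coulomb gauges controls a connection over a $d$-dimensional ball by its curvature, provided the curvature is small in $L^{d/2}$. We remove that hypothesis. For every $d\geq2$, every compact semisimple structure group, and $1<p<2$, each connection $A$ has a Coulomb gauge, possibly discontinuous, whose connection form obeys $\|a\|_{W^{1,p}}\leq C\|F_A\|_{L^p}$. This estimate fails for $p=2$ and $d\geq4$. In its place we prove the weak-type bound $\|\nabla a\|_{L^{2,\infty}}+\|a\|_{L^{4,\infty}}^2\leq C\|F_A\|_{L^2}$. It follows that, over a compact manifold of any dimension, a sequence of connections with bounded Yang--Mills energy has a subsequence that converges weakly in $W^{1,p}$ for all $p<2$, in global Coulomb gauges. We also obtain a {\L}ojasiewicz-type estimate for the Sobolev distance to the flat connections when $1<p\leq2$, in any dimension and without a smallness hypothesis.
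\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a compact Lie group $G$ and a principal $G$-bundle $P$ over a compact Riemannian manifold $(X,g)$ of dimension $d\geq2$. The analysis of the \emph{Yang--Mills energy} $\frac12\|F_A\|_{L^2(X)}^2$ begins with the choice of a gauge in which a connection $A$ is controlled by its curvature $F_A$. The basic tool is due to Uhlenbeck \cite{UhlLp}. Let $B\subset\RR^d$ be the unit ball and $\Theta$ the product connection on $B\times G$. If $d\geq3$ and
\begin{equation}
\label{eq:small}
\|F_A\|_{L^{d/2}(B)}\leq\eps,
\end{equation}
then some gauge transformation $u$ satisfies $d^*(u(A)-\Theta)=0$ and
\begin{equation}
\label{eq:Uhl}
\|u(A)-\Theta\|_{W^{1,p}(B)}\leq C\|F_A\|_{L^p(B)},\qquad d/2\leq p<d.
\end{equation}
Her Weak Compactness Theorem, for sequences with curvature bounded in $L^p$ and $p>d/2$, is deduced from this. When $d\geq5$, however, no bound on the Yang--Mills energy implies \eqref{eq:small} on any ball. In this article we show that \eqref{eq:small} can be omitted.

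Feehan \cite{Feehan}, correcting an assertion in \cite{UhlChern}, studies the global form of \eqref{eq:Uhl}. He proves that if $X$ is closed, $p>d/2$, and $\|F_A\|_{L^p(X)}$ is small, then there is a Coulomb gauge relative to a flat connection $\Gamma$ in which
\begin{equation}
\label{eq:Feehan}
\|u(A)-\Gamma\|_{W^{1,p}(X)}\leq C\|F_A\|_{L^p(X)}^\lambda
\end{equation}
for some $\lambda\in(0,1]$. He also records that \eqref{eq:Uhl} holds for $1<p<d/2$, but still under the hypothesis \eqref{eq:small}.

Meyer and Rivi\`ere \cite{MR} and Tao and Tian \cite{TT} replace \eqref{eq:small} by smallness of a scale-invariant Morrey norm. Caniato and Rivi\`ere \cite{CR} extend results of that kind to weak connections in dimension five. Those connections were introduced by Petrache and Rivi\`ere \cite{PR2}, who prove a closure theorem for them by slicing, without a Sobolev estimate for the connection form.

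For large energy, the closest results concern $d=4$ and $G=\SU(2)$. Petrache and Rivi\`ere \cite{PR1} construct a global singular gauge in which the $L^{4,\infty}$ norm of the connection form is bounded by a function of $\|F_A\|_{L^2}$, and they ask whether a Coulomb gauge can have this property. Wang \cite{Wang} shows that it can, with a constant depending on a bound for the energy. Our results hold for all $d$, they are not restricted to $\SU(2)$, and they are linear in the curvature.

\subsection{Main results}

Unless stated otherwise, $G$ is compact, connected, and semisimple. For $p>1$, let $\sA^p(P)$ be the set of connections on $P$ whose coefficients lie in $L^q$ for every $q<2p$ and whose distributional curvature lies in $L^p$. It contains all smooth connections. A \emph{gauge transformation} is a $W^{1,2}$ section of $\Ad P$. We write $L^{q,\infty}$ for the weak $L^q$ space.

\subsubsection{Existence of local Coulomb gauges for connections with arbitrary curvature}

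\begin{mainthm}[Local Coulomb gauges without a smallness hypothesis]
\label{thm:local}
Let $d\geq2$ and $1<p\leq2$. There is a constant $C=C(d,G,p)$ such that every $A\in\sA^p(B\times G)$ admits a gauge transformation $u$ for which $a=u(A)-\Theta$ obeys $d^*a=0$, has zero normal component on $\partial B$, and satisfies
\begin{align}
\label{eq:strong}
\|a\|_{W^{1,p}(B)}+\|a\|_{L^{2p}(B)}^2&\leq C\|F_A\|_{L^p(B)}&&\text{if }p<2,\\
\label{eq:weak}
\|a\|_{L^{2,\infty}(B)}+\|\nabla a\|_{L^{2,\infty}(B)}+\|a\|_{L^{4,\infty}(B)}^2&\leq C\|F_A\|_{L^2(B)}&&\text{if }p=2.
\end{align}
If $d\leq3$, then the conclusion holds with \eqref{eq:strong} for every $p\in(1,\infty)$.
\end{mainthm}

The range of exponents is sharp. For $d\geq4$ and $G=\SU(2)$, we show in Appendix \ref{sec:examples} that \eqref{eq:strong} fails for every $p\geq2$. In fact, no function of $\|F_A\|_{L^2}$ bounds the least $W^{1,2}$ norm on the gauge orbit of $A$.

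We write $N_p(a)$ for the left-hand side of \eqref{eq:strong} if $p<2$, and for that of \eqref{eq:weak} if $p=2$. Over $X$, derivatives are taken with respect to the reference connection.

\subsubsection{Global Coulomb gauges and weak compactness in every dimension}

\begin{mainthm}[Global Coulomb gauges]
\label{thm:global}
Let $(X,g)$ be a compact Riemannian manifold of dimension $d\geq2$, possibly with boundary, let $A_0$ be a smooth connection on $P$, and let $1<p\leq2$. There is a constant $C=C(A_0,g,G,p)$ such that every $A\in\sA^p(P)$ admits a gauge transformation $u$ for which $a=u(A)-A_0$ has zero normal component on $\partial X$ and
\[
d_{A_0}^*a=0,\qquad N_p(a)\leq C\left(1+\|F_A\|_{L^p(X)}\right).
\]
\end{mainthm}

\begin{maincor}[Weak compactness in every dimension]
\label{cor:compact}
In the setting of Theorem \ref{thm:global}, let $A_n\in\sA^p(P)$ satisfy $\sup_n\|F_{A_n}\|_{L^p(X)}<\infty$. After passing to a subsequence, there are gauge transformations $u_n$ and a connection $A_\infty\in\sA^p(P)$ such that $d_{A_0}^*(u_n(A_n)-A_0)=0$ and
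\begin{enumerate}
\item $u_n(A_n)\rightharpoonup A_\infty$ in $W^{1,q}$ whenever $1<q\leq p$ and $q<2$;
\item $u_n(A_n)\to A_\infty$ in $L^q$ for every $q<2p$;
\item $F_{u_n(A_n)}\rightharpoonup F_{A_\infty}$ in $L^p$.
\end{enumerate}
\end{maincor}

The case $p=2$ applies to any sequence of smooth connections with bounded Yang--Mills energy. No equation is imposed on the $A_n$, and no subset of $X$ is removed.

\subsubsection{Estimate for the distance to the flat connections}

\begin{mainthm}[Distance to the flat connections without a smallness hypothesis]
\label{thm:flat}
Let $(X,g)$ be closed and of dimension $d\geq2$, let $G$ be simply connected, and let $1<p\leq2$. There are constants $\lambda=\lambda(X,G)\in(0,1]$ and $C=C(g,G,p)$ such that the following holds. For every principal $G$-bundle $P$ and every $A\in\sA^p(P)$, there are a smooth flat connection $\Gamma$ on a principal $G$-bundle $P_0$ and a $W^{1,2}$ isomorphism $u:P_0\to P$ with
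\[
d_\Gamma^*(u^*A-\Gamma)=0,\qquad N_p(u^*A-\Gamma)\leq C\left(\|F_A\|_{L^p(X)}^\lambda+\|F_A\|_{L^p(X)}\right).
\]
\end{mainthm}

Thus a version of \eqref{eq:Feehan} holds in every dimension with the Yang--Mills energy on its right-hand side.

\begin{rmk}[Discontinuous gauge transformations]
The bundles $P_0$ and $P$ need not be topologically isomorphic. For instance, every bundle over $S^d$ with $d\geq5$ has connections of arbitrarily small energy, obtained by dilation. One must therefore allow $u$ to be discontinuous.
\end{rmk}

\begin{rmk}[Groups that are not semisimple]
For any compact connected $G$, the central part of a connection can be put in Coulomb gauge by linear Hodge theory, with its harmonic part reduced modulo a lattice. Our proofs apply to the semisimple part. Hence Theorems \ref{thm:local} and \ref{thm:global} hold for such groups if the squared norm in $N_p(a)$ is applied only to the semisimple part of $a$.
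\end{rmk}

\subsection{Outline}

We use the gauge that minimizes the $L^2$ norm of the connection form. This gauge is classical, see \cite{DZ}, and is also used in \cite{Wang}. For a flat connection it is an energy-minimizing harmonic map into $G$.

Section \ref{sec:prelim} collects notation and known results. In Section \ref{sec:L2} we construct gauges with $\|a\|_{L^2}^2\leq C\|F_A\|_{L^s}$ for $s>1$, by induction on scales. In Section \ref{sec:higher} we use them as competitors, and we prove an $L^{2p}$ estimate by comparison with harmonic maps. The threshold $p=2$ appears because minimizing maps into $G$ are singular only in codimension four.

Section \ref{sec:endpoint} treats $p=2$. Its use of cone splitting, drops in density, and approximating planes follows Cheeger and Naber \cite{CN} and Naber and Valtorta \cite{NV}. The additional difficulty here is that the curvature perturbs the monotonicity formula by terms that are only square-summable over scales. We show that their effect is quadratic. The main results are proved in Section \ref{sec:proofs}.

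\section{Preliminaries}
\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:endpoint}, the group $G$ is \emph{simply connected}. We realize it as a group of unitary matrices and fix an invariant inner product on its Lie algebra $\fg$. We write $\alpha\lesssim\beta$ for $\alpha\leq C\beta$, and
\[
[v]_{q,U}:=\left(\frac1{|U|}\int_U|v|^q\right)^{1/q},\qquad M_sv(x):=\sup_{r>0}\,[v]_{s,B_r(x)}.
\]
The operator $M_s$ is bounded on $L^q$ for $q>s$.

For a $\fg$-valued one-form $a\in L^2$ and a $G$-valued map $h\in W^{1,2}$, put $F_a=da+a\wedge a$ and $a^h=h^{-1}ah+h^{-1}dh$. If $F_a\in L^1$, then $F_{a^h}=h^{-1}F_ah$. Moreover,
\begin{equation}
\label{eq:transition}
|d(h^{-1}h')|\lesssim|a^h|+|a^{h'}|.
\end{equation}
For a Lipschitz metric, $1<q<\infty$, and $r\leq1$, one has the interior elliptic estimate
\begin{equation}
\label{eq:elliptic}
r[\nabla a]_{q,B_r}\lesssim[a]_{q,B_{2r}}+r\big[|da|+|d^*a|\big]_{q,B_{2r}}.
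\end{equation}
Finiteness of the right-hand side implies that $a\in W^{1,q}(B_r)$.

\begin{lem}[Projection onto $G$]
\label{lem:projection}
(See Hardt and Lin \cite[Section 6]{HL}.)
If $w\in W^{1,2}(\Omega)$ takes values in the convex hull of $G$, there is $\Pi w\in W^{1,2}(\Omega;G)$ with
\[
|\Pi w-w|\leq C\dist(w,G),\qquad\int_{\{w\notin G\}}|d\Pi w|^2\leq C\int_{\{w\notin G\}}|dw|^2,
\]
where $C=C(G)$.
\end{lem}

Here $\Pi w$ is obtained from a generic translate of a retraction onto $G$ that is singular in codimension three. The resulting map is the identity on $G$ and is uniformly Lipschitz near $G$, which gives the first inequality.

\begin{lem}[Higher integrability by approximation]
\label{lem:CP}
(See Caffarelli and Peral \cite{CP} and Shen \cite[Section 4.2]{Shen}.)
Given $2<q_0<q$ and $N\geq1$, there are $\kappa>0$ and $C$ such that the following holds. Let $a\in L^2(4B_0)$ and $h\in L^{q_0}(4B_0)$, where $B_0\subset\RR^d$ is a ball. Suppose that for every ball $B'$ with $4B'\subset4B_0$ there is $\bar a$ with
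\[
[\bar a]_{q,2B'}\leq N\lambda,\qquad[a-\bar a]_{2,2B'}\leq\kappa\lambda,\qquad\text{where }\lambda=[a]_{2,4B'}+[h]_{2,4B'}.
\]
Then $[a]_{q_0,B_0}\leq C([a]_{2,4B_0}+[h]_{q_0,4B_0})$.
\end{lem}

We also use the following facts about locally energy-minimizing maps $v$ into $G$; see Schoen and Uhlenbeck \cite{SU1} and Simon \cite{Simon}.
\begin{enumerate}
\item If $r[dv]_{2,B_r}$ is small enough, then $v$ is smooth on $B_{r/2}$ and $\sup_{B_{r/2}}|dv|\lesssim[dv]_{2,B_r}$. For a constant metric, $v$ is analytic off its singular set.
\item If every minimizing tangent map $\RR^3\to G$ is constant, then the singular set has Hausdorff dimension at most $d-4$, and is empty if $d\leq3$.
\item By the {\L}ojasiewicz--Simon inequality, the energy takes finitely many values on any $C^\infty$-compact set of harmonic maps $S^3\to G$.
\end{enumerate}

\section{Existence of gauges with an $L^2$ bound on the connection form}
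\label{sec:L2}

\begin{lem}[Gluing of gauges]
\label{lem:glue}
Let $A$ be an $L^2$ connection on $P$ and $\Gamma$ a flat connection on $P_0$, over a Riemannian manifold $\Omega$. Let $U_1,\dots,U_n$ be open sets over which $P_0$ has parallel sections. Let $\chi_i:\Omega\to[0,1]$ be supported in $U_i$, with $|d\chi_i|\leq N$, and suppose that the interiors $V_i$ of the sets $\{\chi_i=1\}$ cover $\Omega$. Given $W^{1,2}$ isomorphisms $u_i:P_0\to P$ over $U_i$, there is such an isomorphism $u$ over $\Omega$ with
\[
\int_\Omega|u^*A-\Gamma|^2\leq C\sum_i\int_{U_i}|u_i^*A-\Gamma|^2+CN^2\sum_{i,j}\int_{U_i\cap U_j}|u_i^{-1}u_j-1|^2,
\]
where $C=C(n,G)$.
\end{lem}

\begin{proof}
Suppose that $u$ has been defined on $V=V_1\cup\dots\cup V_{j-1}$. On $V\cap U_j$, use a parallel section of $P_0$ to regard $h=u_j^{-1}u$ as a $G$-valued map, and replace $u$ by
\[
u_j\,\Pi\big(\chi_j+(1-\chi_j)h\big).
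\]
This equals $u$ off the support of $\chi_j$ and equals $u_j$ on $V\cap V_j$. It therefore extends to $V\cup V_j$. By Lemma \ref{lem:projection} and induction on $j$, we have $|u_i^{-1}u-1|\lesssim\sum_{l,l'}|u_l^{-1}u_{l'}-1|$ pointwise, where the sum includes the terms defined at the point. The integral bound now follows at each stage from \eqref{eq:transition} and Lemma \ref{lem:projection}.
\end{proof}

\begin{prop}[$L^2$ bound in terms of the $L^s$ norm of the curvature]
\label{prop:L2}
Let $1<s<2$ and let $Q\subset\RR^d$ be a cube or a ball. If $a\in L^{2s}(Q)$ and $F_a\in L^s(Q)$, there is $h\in W^{1,2}(Q;G)$ with
\[
[a^h]_{2,Q}^2\leq C(d,G,s)\,[F_a]_{s,Q}.
\]
\end{prop}

\begin{proof}
By scaling and a bi-Lipschitz change of variables, we may take $Q$ to be the unit cube. Dilation and mollification approximate $a$ in $L^{2s}$ and $F_a$ in $L^s$, and the conclusion passes to weak limits of $h$. So we may assume that $a$ is smooth on $\bar Q$. For a cube $Q'\subset Q$, put $E(Q')=\min_h\int_{Q'}|a^h|^2$.

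The radial gauge $h_z$ centered at $z$ satisfies
\begin{equation}
\label{eq:radial}
|a^{h_z}(y)|\lesssim|y-z|\int_0^1|F_a|(z+t(y-z))\,dt.
\end{equation}
Integrating over $y$ and $z$, we find a radial gauge $h_*$ with $\|a^{h_*}\|_{L^1(Q)}\lesssim\|F_a\|_{L^1(Q)}$.

Let $N\geq3$ be an integer. Cover $Q$ by the subcubes $Q_i$ of side $2/N$ with vertices in $N^{-1}\mathbb Z^d$, and let $h_i$ attain $E(Q_i)$. Multiply $h_i$ on the right by a suitable constant. Then \eqref{eq:transition} and the Poincar\'e inequality give
\[
[h_i-h_*]_{1,Q_i}\leq CN^{-1}[a^{h_i}]_{2,Q_i}+C_N\|F_a\|_{L^1(Q)}.
\]
This bounds the mean of $h_i^{-1}h_j-1$ on each overlap. A second application of the Poincar\'e inequality yields
\[
N^2\int_{Q_i\cap Q_j}|h_i^{-1}h_j-1|^2\leq C\big(E(Q_i)+E(Q_j)\big)+C_N\|F_a\|_{L^1(Q)}^2.
\]
The left-hand side is also at most $CN^{2-d}$, because $G$ is compact. Group the $Q_i$ into $3^d$ disjoint families and apply Lemma \ref{lem:glue}. We obtain
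\begin{equation}
\label{eq:recursion}
E(Q)\leq C\sum_iE(Q_i)+\min\left\{CN^2,\,C_N\|F_a\|_{L^1(Q)}^2\right\},
\end{equation}
with $C$ independent of $N$. Since $s<2$, the minimum is at most $C_N'\int_Q|F_a|^s$.

Fix $\sigma>0$. Let $\Lambda$ be the least constant such that
\[
E(Q')\leq\Lambda\,\ell^{2s-2}\int_{Q'}(|F_a|+\sigma)^s
\]
for all cubes $Q'\subset Q$, where $\ell$ is the side of $Q'$. It is finite, since \eqref{eq:radial} gives $E(Q')\lesssim\ell^{d+2}\sup|F_a|^2$. Apply \eqref{eq:recursion}, rescaled, to each $Q'$. This gives $\Lambda\leq CN^{2-2s}\Lambda+C_N'$. As $s>1$, a large fixed $N$ bounds $\Lambda$ in terms of $d$, $G$, and $s$. Now let $\sigma\to0$.

With $\eps=\|F_a\|_{L^s(Q)}$ we have $E(Q)\lesssim\eps^s$, which suffices if $\eps\leq9$. Otherwise take $N$ comparable to $\eps^{1/2}$ in \eqref{eq:recursion}, to get $E(Q)\lesssim N^{2-2s}\eps^s+N^2\lesssim\eps$.
\end{proof}

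\section{Higher integrability for minimizing gauges}
\label{sec:higher}

Let $\Omega\subset\RR^d$ be a bounded open set. Let $g$ be a metric on $\Omega$ with Lipschitz constant at most one and $\frac12|\cdot|\leq|\cdot|_g\leq2|\cdot|$. Let $c$ be a Lipschitz $\fg$-valued one-form and $\mu\geq0$ a constant with $|c|^2+|d^*c|\leq\mu$. In the applications, $c$ represents the reference connection.

\begin{defn}[Minimizing connection form]
A form $a\in L^2(\Omega)$ is \emph{minimizing of class $p$} if it is gauge equivalent to an element of $\sA^p(\Omega\times G)$ and
\[
\int_\Omega|a-c|_g^2\,d\vol_g\leq\int_\Omega|a^h-c|_g^2\,d\vol_g
\]
for every $h\in W^{1,2}(\Omega;G)$ equal to $1$ off a compact subset of $\Omega$. We then put $f:=|F_a|+\mu$.
\end{defn}

The Euler--Lagrange equation is $d_c^*(a-c)=0$. Hence
\begin{equation}
\label{eq:EL}
|d^*a|\lesssim\sqrt\mu\,|a|+\mu,\qquad|da|+|d^*a|\lesssim|a|^2+f.
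\end{equation}
When a ball of radius $r$ is rescaled to unit size, $a$ and $c$ are multiplied by $r$, and $f$ and $\mu$ by $r^2$.

\subsection{Caccioppoli inequality and compactness}

The next argument adapts one of Hardt, Kinderlehrer, and Lin \cite{HKL}.

\begin{lem}[Universal energy bound]
\label{lem:Cacc}
Let $a$ be minimizing of class $p$ and let $1<s<\min\{p,2\}$. There is $\gamma=\gamma(d,G,s)\in(0,2s-2)$ such that, whenever $B_{2r}\subset\Omega$,
\begin{align}
\label{eq:universal}
[a]_{2,B_r}^2&\lesssim r^{-2}+[f]_{s,B_{2r}},\\
\label{eq:Gehring}
[a]_{2+\gamma,B_r}^2&\lesssim[a]_{2,B_{2r}}^2+[f]_{s,B_{2r}}.
\end{align}
\end{lem}

\begin{proof}
Let $s_0=(1+s)/2$. Proposition \ref{prop:L2} gives $b=a^h$ on $B_{2r}$ with $[b]_{2,B_{2r}}^2\lesssim[f]_{s_0,B_{2r}}$. Multiply $h$ on the right by a constant, so that $1$ is a point of $G$ nearest to the mean of $h$.

For $r\leq\rho<\rho'<2r$, choose a cutoff $\chi$ equal to one on $B_\rho$ and supported in $B_{\rho'}$. Test minimality with $\Pi(\chi h+1-\chi)$. Since $|dh|\lesssim|a|+|b|$, we find
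\[
\int_{B_\rho}|a|^2\leq C\int_{B_{\rho'}\setminus B_\rho}|a|^2+\frac C{(\rho'-\rho)^2}\int_{B_{2r}}|h-1|^2+Cr^d[f]_{s_0,B_{2r}}.
\]
Hole filling and iteration \cite[Chapter 6]{Giusti} give
\[
[a]_{2,B_r}^2\lesssim r^{-2}[h-1]_{2,B_{2r}}^2+[f]_{s_0,B_{2r}}.
\]
As $h$ is bounded, this proves \eqref{eq:universal}. By the Sobolev--Poincar\'e inequality, it also gives
\[
[a]_{2,B_r}^2\lesssim[a]_{2d/(d+2),B_{2r}}^2+[f]_{s_0,B_{2r}}.
\]
Apply this on all smaller balls, and bound the last term by the mean of $M_{s_0}(f1_{B_{2r}})\in L^s$. Gehring's lemma \cite[Chapter 6]{Giusti} then yields \eqref{eq:Gehring}.
\end{proof}

\begin{lem}[Limits of minimizing forms]
\label{lem:limits}
Let $a_n$ be minimizing of class $p$ on a ball, for metrics that converge in the Lipschitz norm to a constant metric. Let $1<s<\min\{p,2\}$.
\begin{enumerate}
\item If $\|f_n\|_{L^s}\to0$, then a subsequence of $a_n$ converges in $L^2_{\rm loc}$ to $v^{-1}dv$, where $v$ is a locally energy-minimizing map into $G$.
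\item If $\|a_n\|_{L^2}^2+\|f_n\|_{L^s}\lesssim\lambda_n^2$ and $\lambda_n\to0$, then a subsequence of $a_n/\lambda_n$ converges in $L^2_{\rm loc}$ to a closed and coclosed form.
\end{enumerate}
\end{lem}

\begin{proof}
In each case the sequence is locally bounded in $L^{2+\gamma}$, by Lemma \ref{lem:Cacc}. It is then locally bounded in $W^{1,1+\gamma/2}$, by \eqref{eq:EL} and \eqref{eq:elliptic}, and so precompact in $L^2_{\rm loc}$. Assertion (2) follows from \eqref{eq:EL}.

In case (1) the limit is flat, so it equals $v^{-1}dv$ by Proposition \ref{prop:L2}. For fixed $h$, the minimizing inequality passes to the limit. Every competitor for $v$ has the form $vh$.
\end{proof}

\subsection{Minimizing harmonic maps into a compact Lie group}

For $G=\SU(2)$, the dimension bound below is due to Schoen and Uhlenbeck \cite{SU2}. We understand that J.~Krantz has obtained it for most simple groups. The passage to $L^q$ estimates is in the spirit of \cite{CN}. We give a short proof for every $G$.

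\begin{prop}[Singularities have codimension four]
\label{prop:harmonic}
Let $v:B_2\to G$ be locally energy-minimizing. Its singular set has dimension at most $d-4$, and
\[
\|dv\|_{L^q(B_1)}\leq C(d,G,q)\|dv\|_{L^2(B_2)}
\]
for all $q<4$. If $d\leq3$, this holds for all $q<\infty$.
\end{prop}

\begin{proof}
Let $\alpha$ be the pullback of the Maurer--Cartan form by a minimizing tangent map $\RR^3\to G$. Differentiating $\int|\alpha^{\exp t\eta}|^2$ twice at $t=0$ gives
\begin{equation}
\label{eq:stable}
\int_{\RR^3}|d\eta|^2+\langle[\alpha,\eta],d\eta\rangle\geq0\qquad\text{for all }\eta\in C_c^\infty(\RR^3\setminus\{0\};\fg).
\end{equation}
The restriction of $\alpha$ to $S^2$ is smooth, flat, and coclosed. Hence $\alpha=*d\xi$ for some $\xi:S^2\to\fg$ with mean zero. In conformal coordinates, $\alpha_1=-\partial_2\xi$ and $\alpha_2=\partial_1\xi$, and flatness reads
\[
(\partial_1^2+\partial_2^2)\xi=-[\partial_1\xi,\partial_2\xi].
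\]
Invariance of the inner product gives $\sum_i\langle[\alpha_i,\xi],\partial_i\xi\rangle=-2\langle\xi,[\partial_1\xi,\partial_2\xi]\rangle$. Integrating by parts and using the first eigenvalue of $S^2$, we obtain
\[
\int_{S^2}|d\xi|^2+\langle[\alpha,\xi],d\xi\rangle=-\int_{S^2}|d\xi|^2\leq-2\int_{S^2}|\xi|^2.
\]
If $\xi\neq0$, then \eqref{eq:stable} with $\eta=\phi(r)\xi$ gives $\int_0^\infty r^2\phi'^2\,dr\geq2\int_0^\infty\phi^2\,dr$ for all $\phi\in C_c^\infty(0,\infty)$. This is false, since the best constant in Hardy's inequality is $1/4$. Thus $\alpha=0$, and the dimension bound follows.

By \eqref{eq:universal} and Lemma \ref{lem:limits}, minimizers on $B_2$ form a compact set in $W^{1,2}_{\rm loc}$. For each minimizer, cover its singular set in $\bar B_1$ by finitely many balls centered in $\bar B_1$, with radii $r_i\leq1/4$ and $\sum r_i^{d-q}\leq1/2$. No balls are needed if $d\leq3$. By the small-energy estimate, all nearby minimizers have uniformly bounded gradient on the rest of $B_1$. By compactness, finitely many such covers suffice. The finite quantity $J(t)=\sup_v\int_{B_1}\min\{|dv|,t\}^q$ therefore satisfies $J(t)\leq C+J(t)/2$, by scaling.

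Letting $t\to\infty$ gives $\|dv\|_{L^q(B_1)}\leq C$. This proves the assertion unless $\|dv\|_{L^2(B_2)}$ is small, and then the small-energy estimate applies.
\end{proof}

A linear change of variables and a covering argument extend the proposition uniformly to our constant metrics.

\subsection{A reverse H\"older inequality}

\begin{thm}[Reverse H\"older inequality for minimizing forms]
\label{thm:RH}
Let $1<p<2$, or let $d\leq3$ and $1<p<\infty$. There are positive constants $r_1$ and $C$, depending on $d,G,p$, such that every minimizing form of class $p$ satisfies
\[
[a]_{2p,B_r}^2\leq C\left([a]_{2,B_{2r}}^2+[f]_{p,B_{2r}}\right)\qquad\text{if }r\leq r_1\text{ and }B_{2r}\subset\Omega.
\]
\end{thm}

\begin{proof}
Fix $1<s<\min\{p,2\}$ and an exponent $q>2p$ allowed in Proposition \ref{prop:harmonic}. We claim that there is $N$ with the following property. For each $\kappa>0$ there is $\delta>0$ such that, if
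\[
r\leq\delta,\qquad[a]_{2,B_{4r}}\leq\lambda,\qquad[f]_{s,B_{4r}}\leq\delta\lambda^2,
\]
then some $\bar a$ satisfies $[\bar a]_{q,B_{2r}}\leq N\lambda$ and $[a-\bar a]_{2,B_{2r}}\leq\kappa\lambda$.

Suppose that this fails along a sequence with $\delta_n\to0$. Rescale so that $r=1$, and assume that $\lambda_n\to\lambda_\infty\in[0,\infty]$. If $\lambda_\infty=\infty$, then $\bar a=0$ works for large $n$, by \eqref{eq:universal}. Otherwise Lemma \ref{lem:limits} gives a subsequence with $a_n/\lambda_n\to\alpha$ in $L^2(B_2)$, where $[\alpha]_{2,B_4}\leq1$. If $\lambda_\infty=0$, then $\alpha$ is harmonic. If $\lambda_\infty>0$, then $\lambda_\infty\alpha=v^{-1}dv$ and Proposition \ref{prop:harmonic} applies. In both cases $[\alpha]_{q,B_2}\leq N(d,G,q)$, so $\bar a=\lambda_n\alpha$ works for large $n$. This proves the claim.

Now apply Lemma \ref{lem:CP} with $q_0=2p$ and $h^2=C\delta^{-1}M_s(f1_{4B_0})$. The operator $M_s$ is bounded on $L^p$, and a covering argument changes the ratio of the radii from four to two.
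\end{proof}

\section{The weak $L^4$ estimate for minimizing gauges}
\label{sec:endpoint}

\begin{thm}[Weak $L^4$ estimate]
\label{thm:endpoint}
If $a$ is minimizing of class $2$ on $\Omega$, and $\Omega'\Subset\Omega$, then
\[
\|a\|_{L^{4,\infty}(\Omega')}^2\leq C(d,G,\Omega,\Omega')\left(\|a\|_{L^2(\Omega)}^2+\|f\|_{L^2(\Omega)}\right).
\]
\end{thm}

For $d\leq3$ this follows from Theorem \ref{thm:RH}. We therefore assume $d\geq4$, and put
\[
k=d-4,\qquad s=\frac{2d}{d+1},\qquad s^*=\frac{2d}{d-1}.
\]
Then $3/2<s<2$, the exponents $s$ and $s^*$ are dual, and $W^{1,s}\subset L^{s^*}$. By Theorem \ref{thm:RH} and \eqref{eq:elliptic}, the form $a$ is locally in $L^{2s}\cap W^{1,s}$. Extend $f$ by zero and set $m=M_sf$, so that $\|m\|_{L^2}\lesssim\|f\|_{L^2}$. Set also $m_r(x)=\sup_{t\leq r}[f]_{s,B_t(x)}$.

\subsection{Decay at points of small energy and the monotonicity formula}

\begin{lem}[Decay at points of small energy]
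\label{lem:decay}
There is $\eps_*=\eps_*(d,G)>0$ such that the following holds. Let $B_r(x)\subset\Omega$, with $r\leq\eps_*$ and $r[a]_{2,B_r(x)}\leq\eps_*$. Put $\eps(t)=t^2[f]_{s,B_t(x)}$.
\begin{enumerate}
\item If $\rho\leq r/4$ and $\eps(t)\leq\eps_*$ for $\rho\leq t\leq r$, then
\[
\rho[a]_{s^*,B_\rho(x)}\lesssim(\rho/r)^{3/4}\,r[a]_{2,B_r(x)}+\sup_{\rho\leq t\leq r}(\rho/t)^{1/2}\eps(t).
\]
\item If $r^2m_r(x)\leq\eps_*$, then $\sup_{t\leq r}[a]_{2,B_t(x)}\lesssim[a]_{2,B_r(x)}+rm_r(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
All balls are centered at $x$. Let $\psi(t)=t^2[\nabla a]_{s,B_t}$, and let $\chi(t)$ be $t$ times the norm of the mean of $a$ on $B_t$. Then $t[a]_{s^*,B_t}\lesssim\chi(t)+\psi(t)$.

Freeze the metric at $x$. By \eqref{eq:EL}, the exterior derivative and the divergence of $a$ are bounded on $B_t$ by a multiple of $H=|a|^2+f+|a|+t|\nabla a|$. Theorem \ref{thm:RH} gives
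\[
t^2[H]_{s,B_{t/2}}\lesssim e(t):=(\chi+\psi)^2+t(\chi+\psi)+\eps(t).
\]
On $B_{t/2}$, the form $a$ is the sum of a form with harmonic coefficients and a potential whose gradient has $L^s$ norm at most $C\|H\|_{L^s(B_{t/2})}$. Thus, for a small fixed $\tau$,
\begin{equation}
\label{eq:iteration}
\psi(\tau t)\leq\tau^{7/4}\psi(t)+C_\tau e(t),\qquad\chi(\tau t)\leq\tau\chi(t)+C_\tau\psi(t).
\end{equation}
We may assume $3\tau\leq\tau^{3/4}$. Put $\phi=\chi+C_\tau\tau^{-1}\psi$. While $\phi$ and $t$ are small, \eqref{eq:iteration} gives
\[
\phi(\tau t)\leq\tau^{3/4}\phi(t)+C\eps(t).
\]
Also $\phi(r/4)\lesssim r[a]_{2,B_r}+\eps(r)$, by \eqref{eq:elliptic} and Theorem \ref{thm:RH}. If $\eps_*$ is small, smallness persists along the radii $t_j=\tau^jr/4$, and iteration proves (1).

For (2), put $\nu=r[a]_{2,B_r}+r^2m_r(x)$. Then $\eps(t)\leq(t/r)^2\nu$, so $\phi(t_j)\lesssim(t_j/r)^{3/4}\nu$ and $e(t_j)\lesssim(t_j/r)^{3/2}\nu$. The first inequality in \eqref{eq:iteration} gives $\psi(t_j)\lesssim(t_j/r)^{3/2}\nu$. The second then gives $\chi(t_j)\lesssim(t_j/r)\nu$.
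\end{proof}

For a $\fg$-valued one-form $\omega$, write $\omega(y-x)$ for the value of $\omega$ at $y$ on the vector $y-x$. Define
\begin{align*}
\theta_\omega(x,r)&=r^{2-d}\int|\omega|_{g(x)}^2\left(1-r^{-2}|y-x|_{g(x)}^2\right)_+^2\,d\vol_{g(x)}(y),\\
W_\omega(x,r)&=r^{-d}\int_{B_{r/4}(x)}|\omega(y-x)|^2\,dy.
\end{align*}
Suppose that $\omega\in W^{1,3/2}\cap L^3$ is flat. Since $\langle[\omega_i,\omega_j],\omega_j\rangle=0$, the tensor $\langle\omega_i,\omega_j\rangle-\frac12|\omega|^2g_{ij}$ has divergence $-\langle d^*\omega,\omega\rangle$. Test this identity with $y-x$ times the weight in $\theta_\omega$, and freeze the metric at $x$. We obtain the \emph{monotonicity formula}
\begin{equation}
\label{eq:mono}
r\partial_r\theta_\omega(x,r)\geq C^{-1}W_\omega(x,r)-Cr^{2-d}\int_{B_{2r}(x)}\left(|d^*\omega|\,|\omega(y-x)|+r|\omega|^2\right)dy.
\end{equation}
The last integral is absent when the metric is constant and $\omega=v^{-1}dv$ for a minimizing map $v$. In that case we write $\theta_v$ for $\theta_\omega$.

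\subsection{Good, active, and cylindrical cubes}

Call $v:\RR^d\to G$ \emph{cylindrical} if it is nonconstant, is locally minimizing for a constant metric, and satisfies $dv(y-z)=0$ for all $z$ in an affine $k$-plane $L$. We call $L$ its \emph{axis}. Such a map is invariant under translations along $L$ and dilations about points of $L$. Its \emph{density} $\theta_v(z,r)$ is independent of $z\in L$ and $r$.

\begin{lem}[Properties of cylindrical maps]
\label{lem:cyl}
Cylindrical maps satisfy
\[
|dv|\lesssim\dist(\cdot,L)^{-1},\qquad\int_{B_1(z)}|dv(e)|^2\gtrsim1
\]
for $z\in L$ and unit vectors $e$ normal to $L$. Their densities form a finite set.
\end{lem}

\begin{proof}
A cylindrical map is singular along $L$, so its density is bounded below. By Lemma \ref{lem:limits}, those with $0\in L$ form a compact family. A singular point off $L$, or a further direction of invariance, would give a singular set of dimension at least $k+1$. Proposition \ref{prop:harmonic} excludes both. Compactness and the small-energy estimate now give the two inequalities.

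After a linear change of variables, $v$ is determined by a harmonic map $S^3\to G$, whose energy is a fixed multiple of the density. These maps form a $C^\infty$-compact set, so they have finitely many energies.
\end{proof}

Fix $\theta_*>0$ smaller than $\lim_{r\to0}\theta_v(x,r)$ at any singular point $x$ of any minimizing map. We also require that $\theta_a(x,r)<\theta_*$ imply $r[a]_{2,B_{r/4}(x)}\leq\eps_*$.

Let $\iota>0$ be a small parameter, \emph{to be chosen after all the others}. For a dyadic cube $Q$ with center $x_Q$ and side $\ell=\ell(Q)$, write $B(Q,t)=B_{t\ell}(x_Q)$. Fix a dyadic number $\ell_*\leq\iota^2$ so small that $B(Q,1/\iota)\subset\Omega$ for every cube of side $\ell_*$ that meets $\Omega'$. We consider only these cubes and their dyadic subcubes. The \emph{content} of a family of cubes is $\sum\ell(Q)^k$.

\begin{defn}[Types of cubes]
Put
\[
\eps(Q)=\Big(\ell^{2s-d}\int_{B(Q,1/\iota)}f^s\Big)^{1/s},\qquad\vartheta(Q)=\max_{x\in\bar Q}\theta_a(x,\ell).
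\]
The cube $Q$ is \emph{good} if $\eps(Q)\leq\iota$, and \emph{bad} otherwise. It is \emph{active} if $\vartheta(Q)\geq\theta_*$. It is \emph{$\delta$-cylindrical} if there is a map $v$, cylindrical for a constant metric within $\delta$ of $g$ on $B(Q,1/\delta)$, such that
\[
\ell^{2-d}\int_{B(Q,1/\delta)}|a-v^{-1}dv|^2\leq\delta.
\]
\end{defn}

By Lemma \ref{lem:cyl}, there is $R_0=R_0(d,G)\geq d$ such that, for small $\delta$, the axis belonging to an active $\delta$-cylindrical cube meets $B(Q,R_0-1)$. Fix $R=1000R_0$. Implicit constants may depend on $R$, but they do not depend on $\delta$ or $\iota$ unless so indicated.

\begin{lem}[Properties of good cubes]
\label{lem:good}
Good cubes satisfy $\vartheta(Q)\lesssim1$. Each of the following holds for all good cubes $Q$ once $\iota$ is small enough in terms of the other parameters in the statement.
\begin{enumerate}
\item Given $\sigma>0$, one has $\theta_a(x,r)\leq\theta_a(x,r')+\sigma$ for $x\in\bar Q$ and $\sigma\ell\leq r\leq r'\leq\ell$.
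\item If $Q$ is inactive, then so are its children.
\item Given $\delta,\tau>0$, there is a dyadic $\eta=\eta(\delta,\tau)\leq\tau$ such that, if $Q$ is active and not $\delta$-cylindrical, then
\[
S(Q):=\{x\in\bar Q:\theta_a(x,\eta\ell)\geq\vartheta(Q)-\eta\}
\]
lies within $\tau\ell$ of an affine $(k-1)$-plane. If $k=0$, this means that $S(Q)$ is empty.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is \eqref{eq:universal}. For the rest, take a sequence of counterexamples with $\iota\to0$ and rescale the cubes to unit size. By Lemma \ref{lem:limits}, a subsequence converges in $L^2_{\rm loc}(\RR^d)$ to $v^{-1}dv$, with $v$ minimizing. Monotonicity of $\theta_v$ proves (1).

In (2), we would find $x$ with $\theta_v(x,1/2)=\theta_v(x,1)=\theta_*$. By \eqref{eq:mono}, $dv(y-x)=0$ near $x$. The regular set is connected, so this holds everywhere by analyticity. Then $v$ is a cone of density $\theta_*$, contrary to the choice of $\theta_*$.

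In (3), let $\eta\to0$, and let $\iota\to0$ so fast that (1) holds with $\sigma=\eta$. Choose $k+1$ points of $S(Q)$, each at distance at least $\tau$ from the affine span of its predecessors. Their limits $x_0,\dots,x_k$ are affinely independent, and $\theta_v(x_i,r)=\lim\vartheta(Q)\geq\theta_*$ for all $r\leq1$. As before, $dv(y-x_i)=0$ everywhere. So $v$ is cylindrical, and the cubes are eventually $\delta$-cylindrical. This is a contradiction.
\end{proof}

We measure the curvature attributed to a cube by
\[
E(Q)=\eps(Q)^2\ell^k+\ell^{-4}|Z_Q|,\qquad Z_Q=B(Q,2R)\cap\{m_\ell>\eps_*\ell^{-2}\}.
\]

\begin{lem}[Summability over all scales]
\label{lem:sum}
We have
\[
\sum_{Q\ \mathrm{bad}}\ell(Q)^k+\sum_{Q\ \mathrm{good\ and\ active}}E(Q)\leq C_\iota\|f\|_{L^2}^2.
\]
\end{lem}

\begin{proof}
Note that $\eps(Q)\leq C_\iota\ell^2\inf_Qm$. The bad cubes and the terms containing $Z_Q$ are therefore controlled by
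\[
\sum_{\ell\ \mathrm{dyadic}}\ell^{-4}\big|\{m>C_\iota^{-1}\ell^{-2}\}\big|\leq C_\iota'\int m^2.
\]
Let $Q$ be good. Each active subcube of side $\ell'$ has energy at least $C^{-1}\ell'^{d-2}$ in a fixed dilate. By \eqref{eq:universal}, there are at most $C(\ell/\ell')^{d-2}$ of them. So the volumes of all active subcubes of $Q$ have sum at most $C|Q|$. Apply this to the maximal good active cubes contained in $\{m^2>t\}$, and integrate in $t$. The result is
\[
\sum_{Q\ \mathrm{good\ and\ active}}|Q|\inf_Qm^2\lesssim\int m^2.
\]
Finally, $\eps(Q)^2\ell^k\leq C_\iota|Q|\inf_Qm^2$.
\end{proof}

\subsection{Estimates along a tree of cylindrical cubes}

Fix a dyadic number $\varrho\leq\ell_*$. No constant below depends on it.

\begin{prop}[Trees of cylindrical cubes]
\label{prop:tree}
There are $C_0\geq1$ and $\delta>0$, depending only on $d$ and $G$, such that the following holds for small $\iota$. Let $Q_0$ be good, active, and $\delta/2$-cylindrical, with side $\ell_0>\varrho$. There is a family $\sT\ni Q_0$ of good active subcubes of $Q_0$ of side greater than $\varrho$, closed under taking ancestors within $Q_0$, with these properties.

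Let $\sS$ consist of the good active children of members of $\sT$ that are not themselves in $\sT$. Then $\sS$ has content at most $C_0\ell_0^k$. If in addition
\begin{equation}
\label{eq:Esmall}
\sum_{Q\in\sT}E(Q)\leq\iota^3\ell_0^k,
\end{equation}
then
\begin{enumerate}
\item the $\delta/2$-cylindrical members of $\sS$ of side greater than $\varrho$ have content at most $\ell_0^k/8$;
\item $\sum_{Q\in\sS}\ell(Q)^k\big(\vartheta(Q)-\vartheta(Q_0)\big)_+\lesssim\sqrt\iota\,\ell_0^k$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $\delta$ small and $\iota\ll\delta$. Rescale so that $\ell_0=1$. Then $\mu\lesssim\iota$, and $g$ has Lipschitz constant at most $\iota^2$. All balls used below are small in the original scale, so Theorem \ref{thm:RH} and Lemma \ref{lem:decay} apply to them. The stopping-time construction is modeled on that of David and Semmes \cite{DS}.

\begin{step}[Comparison with a flat form]
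Let $b=a^h$ minimize the $L^2$ norm for $g$ among all gauges on $B(Q_0,R^4)$. It is a minimizing form with $c=0$, so $d^*b=0$. By Proposition \ref{prop:L2}, $\|b\|_{L^2}^2\lesssim\iota$. The form $\omega=-dh\,h^{-1}$ is flat, is locally in $L^{2s}\cap W^{1,s}$, and satisfies $a-\omega=hbh^{-1}$. By \eqref{eq:EL},
\begin{equation}
\label{eq:tension}
|a-\omega|=|b|,\qquad|d^*\omega|\lesssim|b||\omega|+\sqrt\mu\,|a|+\mu.
\end{equation}

Suppose that $Q\subset Q_0$, and that $Q$ and its ancestors in $Q_0$ are good. Lemma \ref{lem:decay}(1), applied to $b$, gives
\begin{equation}
\label{eq:beta}
\beta(Q):=\ell[b]_{s^*,B(Q,R^3)}\lesssim\ell^{3/4}\sqrt\iota+\max_{Q\subset P\subset Q_0}\Big(\frac\ell{\ell(P)}\Big)^{1/2}\eps(P)\lesssim\sqrt\iota.
\end{equation}
Theorem \ref{thm:RH} and \eqref{eq:universal}, applied to $a$ and $b$, give $\ell[\omega]_{2s,B(Q,R^3)}\lesssim1$. Since $s$ and $s^*$ are dual,
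\begin{equation}
\label{eq:cubic}
\int_{B(Q,R^3)}|b||\omega|^2\lesssim\ell^{d-3}\beta(Q).
\end{equation}
\end{step}

\begin{step}[Approximating planes]
Suppose further that $Q$ is active and $\delta$-cylindrical. For an affine $k$-plane $L$, let $\pi_L$ be the orthogonal projection onto $L$, and let $\omega_L$ be the restriction of $\omega$ to vectors parallel to $L$. Put
\[
\xi_L(y)=|\omega(y-\pi_Ly)|+\ell|\omega_L(y)|,\qquad D(Q)=\min_L\ \ell^{-d}\int_{B(Q,R^2)}\xi_L^2.
\]
Testing with the axis of the cylindrical map shows that $D(Q)\lesssim\delta$.

By Lemma \ref{lem:cyl}, the quadratic form $M(e)=\ell^{2-d}\int_{B(Q,R)}|\omega(e)|^2$ has four eigenvalues bounded below. Let $V$ be the span of the corresponding eigenvectors, so that $|\pi_Ve|^2\lesssim M(e)$. Suppose that two planes satisfy $\ell^{-d}\int_{B(Q,R)}(\xi_L^2+\xi_{L'}^2)\leq t^2$, with $t$ small. Then $M(e)\lesssim t^2$ for unit vectors $e$ parallel to either plane. With $z=\pi_Lx_Q$ and $z'=\pi_{L'}x_Q$, the identity $z-z'=(y-z')-(y-z)$ gives $M(z-z')\lesssim t^2\ell^2$. Both planes are thus close to $z+V^\perp$. Their angle is at most $Ct$, and
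\begin{equation}
\label{eq:planes}
|\dist(x,L)-\dist(x,L')|\lesssim t\,(\ell+|x-x_Q|)\qquad\text{for all }x.
\end{equation}
In particular, the minimum $D(Q)$ is attained by a plane $L_Q$. This plane and the axis satisfy \eqref{eq:planes} with $t=C\sqrt\delta$, so $L_Q$ meets $B(Q,R_0)$. Write $\xi_Q=\xi_{L_Q}$.
\end{step}

\begin{step}[Construction of the tree and bounds for its content]
Define $\sT$ one generation at a time, starting with $Q_0$. Say that a child $Q$ of a member of $\sT$ \emph{fails} in any of the following cases:
\begin{enumerate}
\item[(a)] it is bad;
\item[(b)] it is good and active, but not $\delta$-cylindrical;
\item[(c)] it is good, active, and $\delta$-cylindrical, but the angle between $L_Q$ and $L_{Q_0}$ exceeds $1/10$.
\end{enumerate}
A child $Q$ belongs to $\sT$ if it is active, has side greater than $\varrho$, and no failing cube of the same side has its center in $B(Q,R)$.

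For $Q\in\sT$, let $\gamma(Q)^2$ be the sum of $D(Q')$ over those $Q'\in\sT$ with $x_{Q'}\in B(Q,10R)$ and $\ell/2\leq\ell(Q')\leq2\ell$. Then $\gamma(Q)\lesssim\sqrt\delta$. For these $Q'$, the planes $L_Q$ and $L_{Q'}$ satisfy \eqref{eq:planes} with $t=C\gamma(Q)$. Summing \eqref{eq:planes} along ancestors gives
\begin{equation}
\label{eq:near}
\dist(x_{Q'},L_Q)\leq R_0\ell(Q')+C\sqrt\delta\,\ell(Q)
\end{equation}
whenever $Q,Q'\in\sT$, with $\ell(Q')\leq\ell(Q)$ and $x_{Q'}\in B(Q,5R)$.

Use orthogonal coordinates $x=(x',x'')\in\RR^k\times\RR^4$ in which $L_{Q_0}=\{x''=0\}$. If $k=0$, we give $\RR^k$ measure one. For $P,Q\in\sT$, apply \eqref{eq:near} with an ancestor whose side is comparable to $|x_P-x_Q|+\ell(P)+\ell(Q)$. Its plane has angle at most $1/10$ with $L_{Q_0}$, so
\begin{equation}
\label{eq:Lip}
|x_P''-x_Q''|\leq\tfrac12|x_P'-x_Q'|+3R_0(\ell(P)+\ell(Q)).
\end{equation}
Consequently, for each ball $B'\subset\RR^k$ of radius $r\geq\ell$,
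\begin{equation}
\label{eq:count}
\#\{Q\in\sT:\ell(Q)=\ell,\ x_Q'\in B'\}\lesssim(r/\ell)^k.
\end{equation}

Put $\mathfrak d(x')=\min_{P\in\sT}(\ell(P)+|x'-x_P'|)$. Let $Q$ fail. Members of $\sT$ of side at most $\ell$ have centers outside $B(Q,R-d)$. By \eqref{eq:Lip}, applied with the parent of $Q$, their projections are at distance at least $R\ell/2$ from $x_Q'$. Thus $\mathfrak d$ is comparable to $\ell$ on $B_\ell(x_Q')$. By \eqref{eq:count}, these balls have bounded overlap as $Q$ ranges over all failing cubes.

Each member of $\sS$ either has side $\varrho$ or lies within $R\ell$ of a failing cube of its own side $\ell$. Therefore
\begin{equation}
\label{eq:content}
\sum_{Q\in\sS,\ Q\subset P}\ell(Q)^k\leq C_0\,\ell(P)^k\qquad\text{for all }P\in\sT.
\end{equation}
This proves the first assertion.

From now on assume \eqref{eq:Esmall}. Put $\mathbf D=\sum_{Q\in\sT}D(Q)\ell(Q)^k$, which is a finite sum. The definition of $\gamma$, together with \eqref{eq:beta} and \eqref{eq:count}, gives
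\begin{equation}
\label{eq:squares}
\sum_{Q\in\sT}\gamma(Q)^2\ell(Q)^k\lesssim\mathbf D,\qquad\sum_{Q\in\sT}\beta(Q)^2\ell(Q)^k\lesssim\iota.
\end{equation}
\end{step}

\begin{step}[The error term near one cube]
For $Q\in\sT$, let $U_Q$ be $B(Q,R)$ with the balls $B(P,R)$ removed, for all $P\in\sT$ of side $\ell/2$. Call $Q$ \emph{exposed} if $U_Q$ contains a point $y$ within $\ell$ of $L_Q$.

In that case no smaller $P\in\sT$ has $|x_P'-y'|\leq2\ell$. Indeed, \eqref{eq:Lip} would put $x_P$ in $B(Q,5R)$, and \eqref{eq:near} would then give $|x_P-y|\leq10R_0\ell$. So $y$ would have been removed by the ancestor of $P$ of side $\ell/2$. Thus $\mathfrak d$ is comparable to $\ell$ on $B_\ell(y')$. As in Step 3, the exposed cubes have content at most $C$.

We claim that
\begin{equation}
\label{eq:onecube}
\ell^{2-d}\int_{U_Q}|b||\omega|\xi_Q\lesssim\mathfrak q(Q):=\beta(Q)\gamma(Q)+\ell^{-d}|Z_Q|+\beta(Q)1_{\{Q\text{ exposed}\}}.
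\end{equation}
For exposed cubes this follows from \eqref{eq:cubic}, since $\xi_Q\lesssim\ell|\omega|$.

Let $Q$ be unexposed. Points within $\ell/4$ of $U_Q$ are at distance at least $\ell/2$ from the axis. By Lemma \ref{lem:cyl} and \eqref{eq:beta}, both $a$ and $b$ satisfy the small-energy hypothesis of Lemma \ref{lem:decay} at those points, with $r$ a small fixed multiple of $\ell$. For such a point $z\notin Z_Q$, part (2) of that lemma gives
\begin{equation}
\label{eq:pointwise}
[a]_{2,B_t(z)}^2+[b]_{2,B_t(z)}^2+[f]_{s,B_t(z)}\lesssim\ell^{-2}\qquad\text{for all }t\leq r.
\end{equation}
So $|\omega|\lesssim1/\ell$ almost everywhere on $U_Q\setminus Z_Q$. By the Cauchy--Schwarz inequality, this set contributes at most $C\beta(Q)D(Q)^{1/2}$ to \eqref{eq:onecube}.

The set $Z_Q$ is open, and $|Z_Q|\lesssim\iota^s\ell^d$ by the weak-type maximal inequality. Let $y\in U_Q\cap Z_Q$, and let $z$ be a nearest point outside $Z_Q$. Then $t=|y-z|\ll\ell$. Theorem \ref{thm:RH} and \eqref{eq:pointwise} give $[\,|a|+|b|\,]_{3,B_{5t}(y)}\lesssim1/\ell$. Since $B_t(y)\subset Z_Q$, the Vitali covering lemma yields
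\[
\int_{U_Q\cap Z_Q}(|a|+|b|)^3\lesssim\ell^{-3}|Z_Q|.
\]
This proves \eqref{eq:onecube}. By \eqref{eq:Esmall}, \eqref{eq:beta}, and \eqref{eq:squares},
\begin{equation}
\label{eq:qsum}
\sum_{Q\in\sT}\mathfrak q(Q)\ell(Q)^k\lesssim\sqrt\iota\,(1+\mathbf D^{1/2}).
\end{equation}
\end{step}

\begin{step}[Summation of the error terms]
A \emph{marked point} is a point $x$ together with a cube $Q_x\in\sT$ such that $x\in B(Q_x,R/4)$. Define
\[
I(x,r)=r^{2-d}\int_{B_{2r}(x)}|b||\omega||\omega(y-x)|\,dy,\qquad I(x)=\int_{\ell(Q_x)/2}^1I(x,r)\,\frac{dr}r.
\]
For $\ell(Q_x)/2\leq r'\leq r''\leq16R^2$, the estimates \eqref{eq:mono}, \eqref{eq:tension}, and \eqref{eq:cubic} give
\begin{equation}
\label{eq:almost}
\theta_\omega(x,r')+C^{-1}\int_{r'}^{r''}W_\omega(x,r)\,\frac{dr}r\leq\theta_\omega(x,r'')+CI(x)+C\sqrt\iota.
\end{equation}
We claim that every measure $\nu$ on marked points with $\nu\{Q_x\subset P\}\lesssim\ell(P)^k$ for all $P\in\sT$ satisfies
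\begin{equation}
\label{eq:Isum}
\int I(x)\,d\nu\lesssim\sqrt\iota\,(1+\mathbf D^{1/2}).
\end{equation}

Let $P\supset Q_x$ be a cube of $\sT$ with $\ell(P)/2\leq r\leq\ell(P)$, and let $y\in B_{2r}(x)\subset B(P,R)$. Choose a smallest $Q\in\sT$ with $y\in B(Q,R)$. Then $y\in U_Q$. Write
\[
y-x=(y-\pi_{L_Q}y)+(\pi_{L_Q}y-\pi_{L_Q}x)+(\pi_{L_Q}x-x).
\]
Estimate the length of the last vector by applying \eqref{eq:planes} along the ancestors of $Q$. This gives
\[
|\omega(y-x)|\lesssim\frac r{\ell(Q)}\,\xi_Q(y)+|\omega(y)|\Big(\dist(x,L_P)+r\sum_{Q'\supset Q,\ \ell(Q')\leq\ell(P)}\gamma(Q')\Big).
\]
For each $Q'$ in the sum we have $y\in B(Q',R)$. Hence \eqref{eq:onecube} and \eqref{eq:cubic} yield
\begin{equation}
\label{eq:Ibound}
I(x,r)\lesssim\beta(P)\frac{\dist(x,L_P)}{\ell(P)}+\sum_{\substack{Q\in\sT,\ \ell(Q)\leq\ell(P)\\x_Q\in B(P,2R)}}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{k+1}\mathfrak q(Q).
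\end{equation}
A given $Q$ occurs for boundedly many $P$ of each size. After summation over $P$ and integration against $\nu$, the last sum contributes at most $C\sum\mathfrak q(Q)\ell(Q)^k$, which is bounded by \eqref{eq:qsum}.

For the first term, let $Q_x=P_0\subset P_1\subset\cdots$ be the chain of ancestors. By \eqref{eq:planes},
\[
\frac{\dist(x,L_{P_i})}{\ell(P_i)}\lesssim2^{-i}+\sum_{j\leq i}2^{j-i}\gamma(P_j).
\]
The first terms in \eqref{eq:Ibound} therefore have sum at most
\[
C\sqrt\iota+C\Big(\sum_i\beta(P_i)^2\Big)^{1/2}\Big(\sum_i\gamma(P_i)^2\Big)^{1/2}.
\]
Integrating and using \eqref{eq:squares} proves \eqref{eq:Isum}.
\end{step}

\begin{step}[An approximating graph]
Write $L_Q$ as the graph of an affine map $\zeta_Q:\RR^k\to\RR^4$. For each generation of $\sT$, choose smooth functions $\phi_Q\geq0$ supported in $B_{3d\ell/2}(x_Q')$, with $|\nabla^i\phi_Q|\lesssim\ell^{-i}$ for $i\leq2$. We require their sum to be at most one, and to equal one on every ball $B_{d\ell}(x_Q')$ of that generation. Define $\zeta^0=0$ and
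\[
\zeta^j=\zeta^{j-1}+\sum_{\ell(Q)=2^{-j}}w_Q,\qquad w_Q=\phi_Q(\zeta_Q-\zeta^{j-1}).
\]
Let $\zeta$ be the last of these maps.

On the support of $\phi_Q$, the cutoffs of the previous generation sum to one. There $\zeta^{j-1}$ is a convex combination of the affine maps of nearby cubes. By \eqref{eq:planes} and \eqref{eq:Lip}, it follows that $|\nabla^iw_Q|\lesssim\gamma(Q)\ell^{1-i}$ for $i\leq2$. If $\ell(P)\leq\ell(Q)$, then integration by parts gives
\[
\Big|\int\langle\nabla w_P,\nabla w_Q\rangle\Big|\lesssim\big(\gamma(P)^2+\gamma(Q)^2\big)\frac{\ell(P)^{k+1}}{\ell(Q)}.
\]
Sum over the pairs whose supports meet, using \eqref{eq:count} and \eqref{eq:squares}. We obtain
\begin{equation}
\label{eq:graph}
\int_{\RR^k}|\nabla\zeta|^2\lesssim\mathbf D.
\end{equation}

For $x'\in B_d(x_{Q_0}')$, put $x=(x',\zeta(x'))$. If $Q\in\sT$ and $x'\in B_{d\ell}(x_Q')$, then $x$ lies in $B(Q,R/4)$ and within $C\sqrt\delta\,\ell$ of $L_Q$. Mark $x$ by a smallest such cube. Lebesgue measure $dx'$ then satisfies the hypothesis of \eqref{eq:Isum}.

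For such $x$ and $Q$, and $\ell\leq r\leq16R^2\ell$, the number $\theta_\omega(x,r)$ is within $C\sqrt\delta$ of the density of the cylindrical map of $Q$. There are finitely many densities. For small $\delta$, the densities of a cube and its parent must therefore agree, so the density is constant on $\sT$. Now integrate \eqref{eq:almost} in $x'$, with $r'=\ell(Q_x)$ and $r''=16R^2$:
\begin{equation}
\label{eq:Wsum}
\int\!\!\int_{\ell(Q_x)}^{16R^2}W_\omega(x,r)\,\frac{dr}r\,dx'\lesssim\sqrt\delta+\sqrt\iota\,(1+\mathbf D^{1/2}).
\end{equation}

Let $Q\in\sT$ and $8R^2\ell\leq r\leq16R^2\ell$. We can choose $x_0',\dots,x_k'\in B_\ell(x_Q')$, close to the vertices of a regular simplex of size $\ell/2$, such that each $W_\omega(x_i,r)$ is at most a constant times the mean of $W_\omega(x,r)$ over $B_\ell(x_Q')$. The plane $L$ through $x_0,\dots,x_k$ satisfies $\xi_L\lesssim\sum_i|\omega(y-x_i)|$ on $B(Q,R^2)$. Hence
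\[
D(Q)\ell^k\lesssim\int_{B_\ell(x_Q')}W_\omega(x,r)\,dx'.
\]
Average over $r$ and sum over $Q$. By \eqref{eq:count}, $\mathbf D$ is bounded by a multiple of the left-hand side of \eqref{eq:Wsum}. Thus
\begin{equation}
\label{eq:D}
\mathbf D\lesssim\sqrt\delta.
\end{equation}
\end{step}

\begin{step}[Conclusion]
If $Q$ is $\delta/2$-cylindrical, then the cubes of the same side centered in $B(Q,R)$ are $\delta$-cylindrical. So each cube in assertion (1) is near a failing cube of type (a) or (c).

The parent $P$ of a bad cube has $\eps(P)\gtrsim\iota$. By \eqref{eq:Esmall}, the cubes of type (a) have content at most $C\iota$.

Let $Q$ be of type (c). By Step 3, no $w_P$ with $\ell(P)\leq\ell$ has support meeting $B_\ell(x_Q')$. On that ball, $\nabla\zeta$ is therefore within $C\sqrt\delta$ of the slope of the parent's plane, and so of the slope of $L_Q$. Thus $|\nabla\zeta|\geq1/20$ there. These balls have bounded overlap. By \eqref{eq:graph} and \eqref{eq:D}, the cubes of type (c) have content at most $C\sqrt\delta$. Fixing $\delta$ small proves (1).

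For each $Q\in\sS$, choose a point $x$ at which $\vartheta(Q)$ is attained. Mark it by the parent of $Q$, and give it mass $\ell(Q)^k$. By \eqref{eq:content}, the resulting measure satisfies the hypothesis of \eqref{eq:Isum}. By \eqref{eq:beta}, we have $|\theta_a-\theta_\omega|\lesssim\sqrt\iota$ at $(x,\ell(Q))$ and at $(x,1)$. So \eqref{eq:almost} gives
\[
\vartheta(Q)\leq\vartheta(Q_0)+CI(x)+C\sqrt\iota.
\]
Now \eqref{eq:Isum} and \eqref{eq:D} prove (2).
\end{step}

This completes the proof of Proposition \ref{prop:tree}.
\end{proof}

\subsection{Counting active cubes}

\begin{proof}[Proof of Theorem \ref{thm:endpoint}]
Take $C_0$ and $\delta$ from Proposition \ref{prop:tree}, and put $C_1=4C_0$. In a cube of side $\ell$, the subcubes of side $\tau\ell$ that meet the $\tau\ell$-neighborhood of a $(k-1)$-plane have content at most $C\tau\ell^k$. Choose a dyadic $\tau$ with $C\tau\leq1/(4C_1)$. Let $\eta=\eta(\delta/2,\tau)$ be given by Lemma \ref{lem:good}(3). Choose $K$ with $C_1\eta^{-4}e^{-K\eta}\leq1/2$. Finally, choose $\iota$ small.

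Give each good active cube of side $\ell\geq\varrho$ the weight
\[
w(Q)=\begin{cases}
\eta^4\ell^k&\text{if }\ell=\varrho,\\
C_1\ell^ke^{K\vartheta(Q)}&\text{if $\ell>\varrho$ and $Q$ is $\delta/2$-cylindrical},\\
\ell^ke^{K\vartheta(Q)}&\text{otherwise}.
\end{cases}
\]
A \emph{root} is a good active cube that has side $\ell_*$ or has a bad parent. Its \emph{family} consists of the subcubes joined to it by a chain of good active cubes. By Lemma \ref{lem:good}(2), every good active cube lies in exactly one family.

Within a family, we replace each cube $Q$ of side $\ell>\varrho$ by disjoint smaller members of the family. These will cover all the members of side $\varrho$ contained in $Q$. There are three cases.

\smallskip\noindent\emph{Case 1: $Q$ is not $\delta/2$-cylindrical and $\eta\ell<\varrho$.} Use the members of side $\varrho$. Their content is at most $\eta^{-4}\ell^k$, so their weight is at most $w(Q)$.

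\smallskip\noindent\emph{Case 2: $Q$ is not $\delta/2$-cylindrical and $\eta\ell\geq\varrho$.} Use the members of side $\tau\ell$ whose closures meet $S(Q)$, and the members of side $\eta\ell$ in the rest of $Q$. By Lemma \ref{lem:good}(1), the former have $e^{K\vartheta}\leq2e^{K\vartheta(Q)}$, so their weight is at most $w(Q)/2$. The latter have $\vartheta\leq\vartheta(Q)-\eta$, so their weight is at most $C_1\eta^{-4}e^{-K\eta}w(Q)\leq w(Q)/2$.

\smallskip\noindent\emph{Case 3: $Q$ is $\delta/2$-cylindrical.} Use the family $\sS$ of Proposition \ref{prop:tree}. If \eqref{eq:Esmall} holds, then, since $\vartheta$ is bounded, its weight is at most
\[
(C_0+C_1/8)\,\ell^ke^{K\vartheta(Q)}+C_K\sqrt\iota\,\ell^k\leq w(Q).
\]
If \eqref{eq:Esmall} fails, its weight is at most $C_K\ell^k\leq C_K\iota^{-3}\sum_{P\in\sT}E(P)$.

\smallskip
Start from the roots and repeat these replacements until only cubes of side $\varrho$ remain. The trees that occur in Case 3 are pairwise disjoint families of good active cubes. An active cube of side $\ell_*$ can exist only if $\|a\|_{L^2}\gtrsim1$, so those cubes have content at most $C\|a\|_{L^2}^4$. Here and below, constants may depend on $\Omega$ and $\Omega'$. Put $\Lambda^2=\|a\|_{L^2}^2+\|f\|_{L^2}$. Lemma \ref{lem:sum} now gives
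\begin{equation}
\label{eq:final}
\#\{\text{active cubes of side }\varrho\}\lesssim\varrho^{-k}\Lambda^4.
\end{equation}

By Lemma \ref{lem:decay}(2), we have $|a|\leq C_2/\varrho$ at almost every point of an inactive cube of side $\varrho$ at which $m\leq\eps_*\varrho^{-2}$. Together with \eqref{eq:final}, this proves
\begin{equation}
\label{eq:distribution}
|\Omega'\cap\{|a|>t\}|\lesssim t^{-4}\Lambda^4
\end{equation}
for $t\geq C_2/\ell_*$. The inequality is trivial for $t\leq C_3\Lambda$, where $C_3$ is any fixed large constant. In the remaining range, $\Lambda$ is small. Lemma \ref{lem:decay}(2) with $r=\ell_*$ then gives $|a|\lesssim\Lambda+m$ wherever $m\leq\eps_*\ell_*^{-2}$. So $|a|>t$ implies $m\gtrsim\min\{t,1\}\gtrsim t^2$, and \eqref{eq:distribution} follows from Chebyshev's inequality.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Existence of local and global Coulomb gauges}

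\begin{proof}[Proof of Theorem \ref{thm:global}]
The universal cover $\tilde G$ is compact, and $G$ acts on it by conjugation. Minimize $\|u(A)-A_0\|_{L^2(X)}$ over the $W^{1,2}$ sections $u$ of $P\times_G\tilde G$. A minimizing sequence is bounded in $W^{1,2}$. A subsequence converges weakly and almost everywhere, and the transformed connections converge weakly in $L^2$. So a minimizer $u$ exists. The form $a=u(A)-A_0$ obeys $d_{A_0}^*a=0$ and the natural boundary condition.

Suppose first that $X$ is closed. In small charts and trivializations, the connection form of $u(A)$ is minimizing of class $p$, with $c$ representing $A_0$. By \eqref{eq:universal},
\[
\|a\|_{L^2}^2\lesssim1+\|F_A\|_{L^p}.
\]
Theorem \ref{thm:RH} gives the same bound for $\|a\|_{L^{2p}}^2$ when $p<2$. Theorem \ref{thm:endpoint} gives it for $\|a\|_{L^{4,\infty}}^2$ when $p=2$. Now apply the elliptic estimate for $d_{A_0}+d_{A_0}^*$ to
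\[
d_{A_0}a=F_{u(A)}-F_{A_0}-a\wedge a.
\]
That linear estimate holds in $L^q$ for all $1<q<\infty$, and hence in $L^{2,\infty}$ by interpolation for the solution operator. This proves the theorem when $X$ is closed.

If $\partial X\neq\emptyset$, double $X$ using a normal collar, and double $P$ using $A_0$-parallel transport along the normals. The reflected metric and reference connection are Lipschitz, and the reflection of $A$ is of class $\sA^p$. The even extension of $u$ is a minimizer on the double, since any competitor restricts to a competitor on each half. The preceding argument applies on the double.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Use the same construction with $X=\bar B$ and $A_0=\Theta$. We can then take $c=0$ and $\mu=0$, so $f=|F_A|$. Minimality and Proposition \ref{prop:L2} give $\|a\|_{L^2}^2\lesssim\|F_A\|_{L^p}$. By Theorems \ref{thm:RH} and \ref{thm:endpoint}, the same bound holds for $\|a\|_{L^{2p}}^2$ or for $\|a\|_{L^{4,\infty}}^2$, respectively.

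On the ball, coclosed one-forms with zero normal component satisfy $\|a\|_{W^{1,q}}\lesssim\|da\|_{L^q}$ for $1<q<\infty$; see Wehrheim \cite[Chapter 5]{Wehrheim}. By interpolation, they also satisfy the corresponding $L^{2,\infty}$ estimate. Since $da=F_{u(A)}-a\wedge a$, we obtain \eqref{eq:strong} and \eqref{eq:weak}.
\end{proof}

\subsection{Weak compactness}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
Theorem \ref{thm:global} gives Coulomb gauges in which $a_n=u_n(A_n)-A_0$ has $N_p(a_n)$ bounded. Weak compactness gives (1), and Rellich's theorem with interpolation gives (2). In particular, $a_n\wedge a_n$ converges in $L^1$. The curvatures thus converge to $F_{A_\infty}$ as distributions. They are bounded in $L^p$, so (3) holds.
\end{proof}

\subsection{Distance to the flat connections}

Patching arguments for estimates of this type go back to Fukaya \cite{Fukaya}.

\begin{proof}[Proof of Theorem \ref{thm:flat}]
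Put $\eps=\|F_A\|_{L^p(X)}$. Fix a finite cover of $X$ by small convex geodesic balls $U_i$ for an auxiliary metric. Proposition \ref{prop:L2} gives $W^{1,2}$ sections $\sigma_i$ of $P$ over $U_i$ with $\|\sigma_i^*A\|_{L^2}^2\lesssim\eps$. Write $\sigma_j=\sigma_ih_{ij}$. By \eqref{eq:transition} and the Poincar\'e inequality, there are constants $c_{ij}\in G$ with
\[
\|h_{ij}-c_{ij}\|_{L^2(U_i\cap U_j)}\lesssim\eps^{1/2}.
\]
Hence $|c_{ij}c_{jl}-c_{il}|\lesssim\eps^{1/2}$ whenever $U_i\cap U_j\cap U_l\neq\emptyset$.

The cocycle equations define a nonempty real analytic subset of a finite power of $G$. By the {\L}ojasiewicz distance inequality \cite{Loj}, there is an exact cocycle $(c_{ij}')$ with
\[
|c_{ij}'-c_{ij}|\lesssim\min\{1,\eps^\lambda\},
\]
where $\lambda\in(0,1/2]$ depends only on $G$ and the cover. This cocycle defines a flat bundle $(P_0,\Gamma)$ with parallel sections over the $U_i$. Let $u_i:P_0\to P$ send the $i$-th of these sections to $\sigma_i$. Lemma \ref{lem:glue} produces a global $W^{1,2}$ isomorphism $u$ with
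\[
\|u^*A-\Gamma\|_{L^2}\lesssim\eps^{1/2}+\min\{1,\eps^\lambda\}.
\]

Replace $u$ by an isomorphism that minimizes this norm, and put $a=u^*A-\Gamma$. Then $d_\Gamma^*a=0$. In the parallel trivializations, $a$ is minimizing of class $p$ with $c=0$. Theorems \ref{thm:RH} and \ref{thm:endpoint}, together with the interior elliptic estimate, give
\[
N_p(a)\lesssim\|a\|_{L^2}+\|a\|_{L^2}^2+\eps\lesssim\eps^\lambda+\eps.
\]
The constants are independent of $P$ and $\Gamma$.
\end{proof}

\appendix

\section{Sharpness of the range of Sobolev exponents}
\label{sec:examples}

Let $G=\SU(2)$. If $a\in L^4$ and $F_a\in L^2$ on a four-dimensional ball, then the Chern--Simons identity gives
\begin{equation}
\label{eq:CS}
\Big|\int\phi\,\operatorname{tr}(F_a\wedge F_a)\Big|\lesssim\|d\phi\|_{L^4}\left(\|a\|_{L^4}\|F_a\|_{L^2}+\|a\|_{L^4}^3\right)
\end{equation}
for every test function $\phi$. The left-hand side is gauge invariant. For $d>4$, we pull back the examples below by the projection $\RR^d\to\RR^4$, and apply \eqref{eq:CS} on almost every slice $B_{1/2}^4\times\{z\}$ with $|z|<1/2$.

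\begin{exmp}[No $W^{1,2}$ bound in terms of the energy]
Let $A_\rho$ be the standard instanton of scale $\rho$ centered at the origin. Its energy is bounded independently of $\rho$. Given $\sigma>0$, choose $\phi\in C_c^\infty(B_{1/2}^4)$ equal to one near the origin, with $\|d\phi\|_{L^4}\leq\sigma$. For small $\rho$, the left-hand side of \eqref{eq:CS} is bounded below by an absolute positive constant. Since $\sigma$ is arbitrary and $W^{1,2}\subset L^4$ in dimension four, we conclude that
\[
\inf_u\|u(A_\rho)-\Theta\|_{W^{1,2}(B)}\to\infty\qquad\text{as }\rho\to0.
\]
This concentration phenomenon is the reason for the use of $L^{4,\infty}$ in \cite{PR1}.
\end{exmp}

\begin{exmp}[Failure of \eqref{eq:strong} for every $p\geq2$]
Take $A=\Theta+t\xi\,(x_1dx_2+x_3dx_4)$, where $0\neq\xi\in\fg$. In any gauge with $a\in L^4$, the inequality \eqref{eq:CS} gives $t^2\lesssim t\|a\|_{L^4}+\|a\|_{L^4}^3$. Thus $\|a\|_{L^{2p}}^2\gtrsim t^{4/3}$ for large $t$, whereas $\|F_A\|_{L^p}$ is proportional to $t$.
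\end{exmp}

\end{document}
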